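# On the Block Structure of Random Graphs with Constrained Subgraph Densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** A large graph drawn uniformly among those with prescribed edge and triangle densities is described by a graphon of maximum entropy. Radin, Ren and Sadun conjectured that such graphons are multipodal, that is, stochastic block models with finitely many blocks. We prove that every maximizer with values in $(0,1)$ is multipodal. This covers all maximizers at all interior densities, except on a nowhere dense null set below the Erdős–Rényi curve. It also gives multipodality, with no exceptional parameters, for the edge–triangle exponential random graph model and for the lower tail of the triangle count. We further show that, for every graph $H$ and all parameters, every solution of the Chatterjee–Varadhan upper tail problem is multipodal. The proofs adapt the analyticity argument by which capacity achieving channel inputs are shown to be discrete.

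## I. Introduction

A dense random graph that is forced to contain an atypical number of triangles need not stay homogeneous. Large deviation theory reduces the description of such a graph to an entropy optimization over graphons. The optimization is infinite-dimensional and non-convex, yet numerical solutions consistently split the vertices into a few classes.

Two questions arise: (i) is the number of classes always finite, and (ii) does this persist for subgraphs other than the triangle? We address both by treating the rows of a graphon as the inputs of a channel.

### A. Past Work

Chatterjee and Varadhan [1] derived the variational problem for subgraph tails in $G(n,p)$ and showed that its solutions can be non-constant. Lubetzky and Zhao [2] found exactly when this happens for upper tails of regular graphs, and Zhao [3] studied lower tails. Chatterjee and Diaconis [4] obtained the variational problem and the Euler–Lagrange equation for exponential random graph models. The form of the non-constant solutions was left open; see the survey [5].

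Radin, Ren and Sadun [6] conjectured multipodality for the model with fixed edge and triangle densities. Kenyon, Radin, Ren and Sadun proved it for star constraints [7], where a vertex is described by a single number, its degree. For triangles, it has been proved in regions near the Erdős–Rényi curve [8], [9], in a symmetric two-block region [10], and near the boundary of the feasible set [11].

The preprint [12] announces step-function optimizers for generic values of general constraints, by a different route, and we do not use it. A generic statement does not settle the tail problems or the exponential model, whose optimizers select their own densities.

Our method comes from information theory. Smith [13] proved that the optimal input of the peak-limited Gaussian channel is discrete. Shahi, Tuninetti and Devroye [14] proved discreteness of the optimal input modulus for a channel with radar interference. They continue the Karush–Kuhn–Tucker (KKT) function to the complex domain and use the Identity Theorem to rule out an accumulation point of the support. As they stress, this requires a reduction to one real variable. A row of a graphon is a function, so no such reduction is given in advance.

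We also borrow the following ideas:

- assigning a "worth" to each row [11];
- propagating positive definiteness by analytic continuation, which goes back to Calabi [15];
- the lattice argument for supermodular maximization [16];
- excluding ordered arcs of equilibria in analytic monotone systems [17].

### B. Contributions

For edge and triangle constraints, we continue the *second-order* optimality condition to complex rows, together with the KKT equality. An infinite set of rows then generates a compact analytic set of positive dimension, which the maximum principle forbids. The argument needs no small parameter and works on both sides of the Erdős–Rényi curve. It also shows that the entropy is real-analytic on a dense open set.

For upper tails of an arbitrary graph, we show that the rows satisfying the KKT equality are totally ordered. This supplies the single variable needed to argue as in [13], [14].

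### C. Paper organization

Section II sets up the problems. Section III treats triangles, and Section IV treats upper tails of arbitrary graphs. Section V lists what remains open. Supporting proofs are in the Appendices.

## II. Problem formulation and preliminary results

We write $h(u)=-u\log u-(1-u)\log(1-u)$, $\sigma(u)=1/(1+e^{-u})$ and $\operatorname{logit}=\sigma^{-1}=-h'$. The open unit disc is $\mathbb D$. On complex $L^2$ spaces, $\|\cdot\|$ is the usual norm and $\langle u,v\rangle=\int uv$ is the *bilinear* pairing. Functions equal almost everywhere (a.e.) are identified.

### A. Graph model

A *graphon* is a symmetric measurable map $W:[0,1]^2\to[0,1]$. It is *multipodal* if there is a finite measurable partition $(A_i)$ of $[0,1]$ with $W$ constant on each $A_i\times A_j$. It is *nondegenerate* if $0<W<1$ a.e., and *degenerate* otherwise.

For a finite simple graph $H$, let
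$$t_H(W)=\int\prod_{ab\in E(H)}W(x_a,x_b)\prod_{a\in V(H)}dx_a .$$
Let $E(W)$ and $T(W)$ be the densities of an edge and of a triangle. For $0<p<1$, put
$$S(W)=\iint h(W),\qquad I_p(W)=-S(W)-E(W)\operatorname{logit}p-\log(1-p).$$
We study the problems
$$s(\varepsilon,\tau)=\max\{S(W):E(W)=\varepsilon,\ T(W)=\tau\},\tag{1}$$
$$\max\{S(W)+\beta_1E(W)+\beta_2T(W)\},\tag{2}$$
$$\min\{I_p(W):T(W)\le\tau\},\tag{3}$$
$$\min\{I_p(W):t_H(W)\ge\tau\}.\tag{4}$$
They govern, respectively, the constrained model [6], the exponential model [4], and the lower and upper tails of $G(n,p)$ [1]–[3]. Let $\mathcal R$ be the interior of the set of feasible pairs $(\varepsilon,\tau)$.

Every sequence of graphons has a subsequence that converges in cut norm after measure-preserving relabelings [18]. Along it, subgraph densities converge, the graphons converge weakly in $L^2$, and $S$ is upper semicontinuous. Hence all four optima are attained.

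### B. Rows as inputs

The *row* of $x$ is $w_x=W(x,\cdot)\in L^2[0,1]$. For uniform $x$, the law of $w_x$ plays the role of the input distribution. Let $\mathcal S$ be its support. By symmetry, $W$ is multipodal if and only if $\mathcal S$ is finite.

We also regard $W$ as a compact integral operator, and define
$$G(x,y)=\langle w_x,w_y\rangle,\qquad d(w)=\int w,\qquad t(w)=\langle w,Ww\rangle .$$
The function $G$ is the kernel of $W^2$. Thus $G$ is constant only if $W$ is constant.

### C. Trivial Bounds

Let $0<q<1$ and $W_\delta=(1-\delta)W+\delta q$, and let $\nu$ be the measure of $\{W\in\{0,1\}\}$. Concavity of $h$ and its values near $0$ and $1$ give
$$S(W_\delta)\ge(1-\delta)S(W)+\min(q,1-q)\,\nu\,\delta\log\frac1\delta .\tag{5}$$
Also $|T(W_\delta)-T(W)|\le3\delta$.

For $q=\varepsilon=E(W)$, this path preserves $E$ and ends at $T=\varepsilon^3$. If $W$ is non-constant, then $S(W_\delta)>S(W)$ for $\delta>0$. So $s(\varepsilon,\cdot)$ is strictly increasing below the Erdős–Rényi curve $\tau=\varepsilon^3$ and strictly decreasing above it. On the curve, the only maximizer is constant.

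The following facts are proved in Appendix A.

**Proposition 1.**

(a) A nondegenerate, non-constant maximizer in (1) satisfies, for some real $\alpha$ and $\beta\ne0$,
$$W=\sigma(\alpha+\beta G).\tag{6}$$

(b) Let $\mathcal E$ be the set of points of $\mathcal R$ that have a degenerate maximizer. Then $\mathcal E\subset\{\tau<\varepsilon^3\}$, and $\mathcal E$ meets every line $\varepsilon=\text{const}$ in a null set.

(c) The set $\mathcal U=\mathcal R\setminus(\mathcal E\cup\{\tau=\varepsilon^3\})$ is open, and $s$ is continuous on it. In particular, $\mathcal E$ is nowhere dense and null.

## III. Main Result

**Theorem 1.** Every nondegenerate maximizer in (1) is multipodal. Consequently, all maximizers are multipodal at every point of $\mathcal R\setminus\mathcal E$, and in particular at every point of $\mathcal R$ with $\tau\ge\varepsilon^3$.

*Proof.* We may assume that $W$ is non-constant, so (6) holds. Then $w_x=\sigma(\alpha+\beta Ww_x)$ for a.e. $x$. Since $W$ is a compact operator and $\sigma$ is Lipschitz on $\mathbb R$, the set $\mathcal S$ is compact.

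For complex $w\in L^2[0,1]$, put $\ell_w=\alpha+\beta Ww$, so that $\|\ell_w\|_\infty\le|\alpha|+|\beta|\|w\|$. The set
$$\Omega=\{w:1+e^{\alpha+\beta\langle w,v\rangle}\ne0\text{ for all }v\in\mathcal S\}$$
is open and contains all real $w$. On $\Omega$, define
$$\Psi(w)=2\int\log|1+e^{\ell_w}|-\beta\operatorname{Re}t(w).\tag{7}$$
This function corresponds to the marginal entropy in [14]. Let $P$ be the orthogonal projection of $L^2([0,1]^2)$ onto $\operatorname{span}\{1,G\}$.

The optimality conditions, derived in Appendix B, are as follows.

**Proposition 2.** For some constant $\psi_0$,
$$\mathcal S\subset Z:=\{w\in\Omega:\ w=\sigma(\ell_w),\ \Psi(w)=\psi_0\}.\tag{8}$$
Moreover, there is $c>0$ such that for every $\kappa>0$ there is $C<\infty$ for which every bounded real $g$ with $\int g=0$ satisfies
$$\iint\log(1+e^{\alpha+\beta G})\,g(x)g(y)+c\|M\|^2\le(c+\kappa)\|PM\|^2+C(d_g^2+t_g^2).\tag{9}$$
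Here $M=\int g(x)\,w_x\otimes w_x\,dx$, $d_g=\int g(x)d(w_x)\,dx$ and $t_g=\int g(x)t(w_x)\,dx$.

We need two properties of the complex set $Z$, proved in Appendix C.

**Lemma 1.**

(a) There is $C_0$ such that $|t(w)|\le C_0(1+\|w\|)$ on $Z$.

(b) For each non-isolated $z\in Z$ there are $n\ge1$ and an injective holomorphic map $\chi:(2\mathbb D)^n\to\Omega$, with $\chi(0)=z$ and arbitrarily small image, such that:

- $\chi^{-1}(Z)$ is the common zero set of finitely many holomorphic functions;
- $\chi$ maps $\chi^{-1}(Z)\cap\mathbb D^n$ homeomorphically onto a neighborhood of $z$ in $Z$.

Suppose that $\mathcal S$ is infinite. The kernel $J=\varepsilon G-\tau$ is nonzero, so one of the following holds:

1. $J$ has rank one;
2. $J$ has rank at least two.

**Rule out case 1.** Here $G=\tau/\varepsilon\pm\omega\otimes\omega$ with $\omega$ real and bounded. So $W$ has rank at most two, and (6) reads $W(x,y)=\sigma(a+b\,\omega(x)\omega(y))$ with $b\ne0$. Since $\mathcal S$ is infinite, the essential range of $\omega$ has an accumulation point.

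All $3\times3$ determinants $\det[\sigma(a+bu_iv_j)]$ vanish for $u_i,v_j$ in that range. By the Identity Theorem, applied one variable at a time, they vanish for all real $u_i,v_j$. Hence the functions $v\mapsto\sigma(a+buv)$ span a space of dimension at most two.

Differentiating at $u=0$ shows that this space contains $\sigma^{(j)}(a)b^jv^j$ for every $j$. This is impossible, because $\sigma$ is not a polynomial.

**Rule out case 2.** We proceed in five steps.

*Step 1: a positive semidefinite kernel on $\mathcal S$.* There is $\theta>0$ such that all complex $w$ satisfy
$$\|w\|^4-\|P(w\otimes w)\|^2+|t(w)|^2\ge\theta\|w\|^4.\tag{10}$$
Otherwise there are unit vectors $w_j$ with $(1-P)(w_j\otimes w_j)\to0$ and $t(w_j)\to0$. A subsequence of $w_j\otimes w_j$ then converges to a kernel $a+bG$ of norm one and rank one, with
$$\langle a+bG,W\rangle=a\varepsilon+b\tau=0.$$
This kernel is a multiple of $J$, contrary to the assumption of case 2.

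Take $\kappa=c\theta/2$ and the corresponding $C$ in (9). Define
$$B(w,v)=c\langle w,\bar v\rangle^2-(c+\kappa)\big\langle P(w\otimes w),\overline{P(v\otimes v)}\big\rangle-C\big(d(w)\overline{d(v)}+t(w)\overline{t(v)}\big),$$
$$K(w,v)=\frac{e^{-B(w,v)}}{1+e^{\alpha+\beta\langle w,\bar v\rangle}}.\tag{11}$$
The kernel $K$ is Hermitian, and it is holomorphic in $(w,\bar v)$ wherever the denominator is nonzero.

On $\mathcal S\times\mathcal S$, the function $N=-\log K$ is real and continuous. Inequality (9) says that $\iint N(w_x,w_y)g(x)g(y)\le0$. Given $v_i\in\mathcal S$, take for $g$ a combination of normalized indicators of the sets $\{x:\|w_x-v_i\|<r\}$, and let $r\to0$. This gives
$$\sum_{i,j}c_ic_jN(v_i,v_j)\le0\qquad\text{for all real }c_i\text{ with }\sum_ic_i=0.$$
Schoenberg's theorem [19, Ch. 3, Thm. 2.2] states that $e^{-N}$ is positive semidefinite for any symmetric $N$ with this property. So $K$ is positive semidefinite on $\mathcal S$.

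Call a set $\Sigma$ *admissible* if:

- $\mathcal S\subset\Sigma\subset Z$;
- the denominator in (11) does not vanish on $\Sigma\times\Sigma$;
- $K$ is positive semidefinite on $\Sigma$.

The set $\mathcal S$ is admissible, and so is the union of any chain of admissible sets. By Zorn's lemma, we may fix a maximal admissible set $\Sigma$.

*Step 2: $\Sigma$ is bounded.* For $w,v\in\Sigma$, positivity gives
$$|K(w,v)|^2\le K(w,w)K(v,v).\tag{12}$$
By (10), Lemma 1(a) and $|d(w)|\le\|w\|$,
$$B(w,w)\ge\kappa\|w\|^4-C_1(1+\|w\|^2).$$
Also $K(w,w)\le e^{-B(w,w)}$, since the denominator in (11) exceeds one on the diagonal.

For a fixed $v\in\mathcal S$, definition (11) gives $|K(w,v)|\ge e^{-C_2(1+\|w\|^2)}$. Substituting these bounds into (12) yields
$$\kappa\|w\|^4\le C_3(1+\|w\|^2).$$
Thus $\Sigma$ is bounded.

It follows that $B$ is bounded on $\Sigma\times\Sigma$, and by (12) so is $K$. Hence, for some $\gamma>0$,
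$$|1+e^{\alpha+\beta\langle w,\bar v\rangle}|\ge\gamma\qquad(w,v\in\Sigma).\tag{13}$$

*Step 3: $\Sigma$ is compact.* Any sequence in $\Sigma$ has a subsequence $w_j$ converging weakly to some $w$. Inequality (13) passes to the limit for each $v\in\mathcal S$, so $w\in\Omega$.

The functions $\ell_{w_j}$ converge pointwise to $\ell_w$. By (13), the functions $w_j=\sigma(\ell_{w_j})$ are bounded by $1+1/\gamma$. Dominated convergence gives $w_j\to\sigma(\ell_w)$ in norm. Hence $w=\sigma(\ell_w)$, and $w\in Z$ by continuity of $\Psi$.

So the closure of $\Sigma$ is a compact subset of $Z$. It is admissible by (13) and continuity, and maximality shows that it equals $\Sigma$.

*Step 4: $\Sigma$ is locally an analytic set.* Let $z$ be a non-isolated point of $\Sigma$, and take $\chi$ from Lemma 1(b). By (13) and boundedness, we can make its image so small that the denominator in (11) has no zero on $(\Sigma\cup\operatorname{im}\chi)^2$.

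For $\xi\in\mathbb D^n$, let $e_\xi=(\xi^a)_{a\in\mathbb N^n}\in\ell^2$ be the vector of all monomials. Set
$$X=\{\xi\in\mathbb D^n:\chi(\xi)\in\Sigma\},\qquad V=\operatorname{span}\{e_\xi:\xi\in X\},\qquad \widehat X=\{\xi\in\mathbb D^n:e_\xi\in\operatorname{cl}V\}.$$
Then $\widehat X$ is the common zero set of all power series with square-summable coefficients that vanish on $X$. It is therefore an analytic set. Functions holomorphic on $(2\mathbb D)^n$ have geometrically decaying coefficients, so Lemma 1(b) gives $\chi(\widehat X)\subset Z$.

For the same reason, $K(\chi(\xi),\chi(\xi'))$ is a bounded sesquilinear form in $(e_\xi,e_{\xi'})$. Likewise, for each $v\in\Sigma$, $K(\chi(\xi),v)$ is a bounded linear functional of $e_\xi$.

Fix finitely many points of $\Sigma$ with complex coefficients, and add finitely many points $\chi(\xi_i)$ with coefficients $c_i$. The quadratic form of $K$ on this collection is a continuous function of $u=\sum_ic_ie_{\xi_i}\in\ell^2$. It is nonnegative for $u\in V$, and hence for $u\in\operatorname{cl}V$.

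Thus $\Sigma\cup\chi(\widehat X)$ is admissible. By maximality, $X=\widehat X$.

*Step 5: the maximum principle.* Let $\Sigma'$ be the set of non-isolated points of $\Sigma$. It is compact, and it is nonempty because $\mathcal S$ is infinite. Choose $z\in\Sigma'$ of largest norm.

An analytic set contains a non-constant holomorphic disc through each of its non-isolated points (see [20]). By Step 4, there is a non-constant holomorphic map $\phi:\mathbb D\to\Sigma$ with $\phi(0)=z$. Its image is connected and is not a single point, so it lies in $\Sigma'$. Writing $\phi(\zeta)=\sum_ja_j\zeta^j$, we obtain
$$\frac1{2\pi}\int_0^{2\pi}\|\phi(\tfrac12e^{i\vartheta})\|^2d\vartheta=\sum_j4^{-j}\|a_j\|^2>\|z\|^2 .$$
This contradicts the choice of $z$.

Both cases are impossible, so $\mathcal S$ is finite. The remaining assertions follow from Proposition 1(b). ∎

**Corollary 1.**

(a) For all real $\beta_1,\beta_2$, every solution of (2) is multipodal.

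(b) For all $p,\tau\in(0,1)$, every solution of (3) is multipodal.

(c) The function $s$ is real-analytic on a dense open subset of $\mathcal R$.

*Proof.* A solution of (2) or (3) solves (1) for its own densities. So for (a) and (b) it suffices to prove nondegeneracy.

For (2), use (5) with $q=1/2$. If $\nu>0$, the gain of order $\delta\log(1/\delta)$ exceeds the $O(\delta)$ change in the other terms. For (3), the same argument works with $q=\tau/3$, because
$$T(W_\delta)\le(1-\delta)^3T(W)+3\delta q\le\tau .$$

For (c), let $\mathcal U_j$ be the set of points of $\mathcal U$ that have a maximizer with at most $j$ blocks. Such graphons have a compact parameter space, and $s$ is continuous on $\mathcal U$, so $\mathcal U_j$ is closed in $\mathcal U$. By Theorem 1 these sets cover $\mathcal U$. By Baire's theorem, their interiors have dense union.

On $\mathcal U_j$, the function $s$ is the value of a finite-dimensional optimization involving only polynomials and logarithms. That value function is definable in the real exponential field. Every such function is analytic off a closed nowhere dense set [21]. ∎

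## IV. Upper tails of arbitrary subgraphs

For upper tails the Lagrange multiplier has a known sign, and first-order conditions suffice.

**Theorem 2.** Let $H$ be any finite simple graph with at least one edge, and let $p,\tau\in(0,1)$. Every solution of (4) is multipodal. Its blocks can be chosen and ordered so that the matrix of block values is strictly increasing in each index.

*Proof.* Let $W$ be a solution and let $\alpha=\operatorname{logit}p$. For a row $w:[0,1]\to[0,1]$, put
$$R(w)=\sum_{v\in V(H)}\int\prod_{u\sim v}w(x_u)\prod_{ab\in E(H-v)}W(x_a,x_b)\prod_{a\ne v}dx_a .$$
Appendix D shows that $W\ge p$, and that for some $\beta\ge0$ the functional
$$\Phi(w)=2\int\big(h(w)+\alpha w\big)+\beta R(w)$$
satisfies the KKT condition
$$\Phi(w)\le\int\Phi(w_x)\,dx\qquad\text{for all }w.\tag{14}$$
Hence almost every row of $W$ belongs to the set $\mathcal M$ of maximizers of $\Phi$. We show that $\mathcal M$ is finite.

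The polynomial $R$ has bounded nonnegative gradient, while $h$ has infinite slope at $0$ and $1$. So each $w\in\mathcal M$ satisfies $0<w<1$ and
$$w=\Theta(w):=\sigma\big(\alpha+\tfrac\beta2\nabla R(w)\big)\ge p .$$
The map $\Theta$ is real-analytic on $L^\infty$.

If $\beta=0$, or if $H$ has maximum degree one, then $\Theta$ is constant and we are done. Otherwise, since $W\ge p$, there are constants $0<c_1\le c_2$ such that $\Theta'(w)$ is an integral operator with kernel in $[c_1,c_2]$ whenever $p\le w\le1$.

**Reduction to one variable.** Let $w,w'\in\mathcal M$. At any points $y_1,\dots,y_j$,
$$\prod_i(w\vee w')(y_i)+\prod_i(w\wedge w')(y_i)\ge\prod_iw(y_i)+\prod_iw'(y_i).$$
The inequality is strict if $w>w'$ at one of the points and $w<w'$ at another.

The first term of $\Phi$ has the same total on the pairs $(w,w')$ and $(w\vee w',w\wedge w')$. Since $H$ has a vertex of degree at least two, incomparable $w,w'$ would give
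$$\Phi(w\vee w')+\Phi(w\wedge w')>2\max\Phi,$$
which is impossible. So $\mathcal M$ is totally ordered.

For $w\le w'$ in $\mathcal M$, integrating $\Theta'$ along the segment between them gives
$$c_1\big(d(w')-d(w)\big)\le w'-w\le c_2\big(d(w')-d(w)\big).\tag{15}$$
Thus the degree $d(w)$ parametrizes $\mathcal M$ in a Lipschitz way in $L^\infty$. As $\Phi$ is continuous, $d(\mathcal M)$ is compact.

**Rule out an accumulation point.** Suppose $d(\mathcal M)$ is infinite, and let $r_0$ be its largest accumulation point. Choose $r_j\to r_0$ in $d(\mathcal M)\setminus\{r_0\}$. Let $u_j,u_0\in\mathcal M$ be the corresponding rows, and let $A=\Theta'(u_0)$.

By (15), the quotients $v_j=(u_j-u_0)/(r_j-r_0)$ take values in $[c_1,c_2]$, and $v_j-Av_j\to0$ uniformly. A weak $L^2$ limit point $v_0$ therefore satisfies $Av_0=v_0$ and $c_1\le v_0\le c_2$.

Consider the equations
$$w-\Theta(w)=b,\qquad d(w)=r,\tag{16}$$
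for $(w,b)\in L^\infty\times\mathbb R$. Their linearization at $(u_0,0)$ is
$$(v,b)\mapsto\Big(v-Av-b,\ \int v\Big).$$
The operator $A$ is compact on $L^2$ and bounded from $L^2$ to $L^\infty$. So $A^2$ is compact on $L^\infty$, and the linearization is Fredholm of index zero.

It is also injective. Suppose $v-Av=b$ and $\int v=0$, where we may assume $b\ge0$. If $v\ne0$, then $a=\operatorname{ess\,inf}(v/v_0)<0$. The function $f=v-av_0$ is nonnegative and has essential infimum zero. Yet
$$f=Af+b\ge c_1\int f>0,$$
a contradiction. So $v=0$ and $b=0$.

The analytic implicit function theorem now gives a locally unique analytic solution $(w(r),b(r))$ of (16) near $r_0$. Uniqueness implies $b(r_j)=0$ for large $j$. By the Identity Theorem, $b$ vanishes near $r_0$.

Each $w(r)$ is therefore a critical point of $\Phi$, so $\Phi(w(r))$ is constant and $w(r)\in\mathcal M$. Hence $d(\mathcal M)$ contains a neighborhood of $r_0$, contradicting the choice of $r_0$.

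So $\mathcal M$ is finite and $W$ is multipodal. The strict ordering follows from (15). ∎

## V. Conclusion

Optimal graphons have finitely many blocks for the upper tail of every subgraph, for the lower tail of triangles, and for the edge–triangle exponential model. With fixed edge and triangle densities, the same holds throughout the interior of the feasible region, outside the nowhere dense null set $\mathcal E$.

We have not shown that $\mathcal E$ is empty, and we give no numerical bound on the number of blocks. The argument of Section III uses the form of the triangle functional, so it does not cover general families of equality constraints.

## VI. Appendices

### A. Proof of Proposition 1

For a maximizer $W$, let $F=\{0<W<1\}$ and $F_\gamma=\{\gamma<W<1-\gamma\}$.

**Lemma 2.** If $G$ is not a.e. constant on $F$, then $W$ is nondegenerate and (6) holds.

*Proof.* Choose $\gamma$ such that $G$ is non-constant on $F_\gamma$. The directions $1_{F_\gamma}$ and $G1_{F_\gamma}$ move $(E,T)$ independently.

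Add $\delta(\frac12-W)$ outside $F$. By the implicit function theorem, an $O(\delta)$ correction in these two directions restores the constraints. If the complement of $F$ has positive measure, the entropy gains order $\delta\log(1/\delta)$ and loses $O(\delta)$, contradicting optimality. So $W$ is nondegenerate.

The multiplier rule for bounded symmetric perturbations on $F_\gamma$ gives $\operatorname{logit}W=\alpha+\beta G$ there. The multipliers do not change as $\gamma$ decreases, since $1$ and $G$ are independent on the original set. Letting $\gamma\to0$ proves (6). Finally $\beta\neq0$, since $W$ is non-constant. ∎

*Part (a)* follows from Lemma 2, because a non-constant $W$ has non-constant $G$.

*Part (b).* By monotonicity, $s(\varepsilon,\cdot)$ has a finite derivative at almost every $\tau$. At such a point, taking $q=\varepsilon$,
$$S(W_\delta)\le s(\varepsilon,T(W_\delta))\le S(W)+O(\delta).$$
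Then (5) forces $\nu=0$. This proves the null-set assertion.

Now let $(\varepsilon,\tau)\in\mathcal R$ with $\tau>\varepsilon^3$, and suppose $W$ is a degenerate maximizer. By strict monotonicity, $S(W)>0$, and $W$ also maximizes $S$ under $E=\varepsilon$, $T\ge\tau$. So $F$ has positive measure, and by Lemma 2, $G$ equals a constant $\lambda$ on $F$.

First, $G\le\lambda$ a.e. on $\{W=0\}$. Otherwise, moving a small edge mass from $F_\gamma$ to $\{W=0,\ G>\lambda\}$ would increase both $T$ and $S$.

Next, give each vertex an independent uniform sign $\xi$, and consider the graphon
$$W(x,y)+\sqrt\delta\,(\xi+\xi')1_{F_\gamma}(x,y)$$
on $[0,1]\times\{\pm1\}$. It has edge density $\varepsilon$, entropy $S(W)+O(\delta)$, and triangle density $\tau+3a\delta$, where
$$a=\iiint1_{F_\gamma}(x,y)\,1_{F_\gamma}(x,z)\,W(y,z).$$
If $a>0$, mix this graphon with the constant $\varepsilon$, using weight $a\delta$. This keeps $T\ge\tau$ and, by (5), raises the entropy above $S(W)$ for small $\delta$. So $a=0$ for all $\gamma$.

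Thus, for a.e. triple with $(x,y),(x,z)\in F$, we have $W(y,z)=0$, and so $\langle w_y,w_z\rangle\le\lambda$. For fixed $x$, this inequality extends by continuity to all pairs in the support of the law of $w_y$ given $(x,y)\in F$, including diagonal pairs.

Hence $\|w_y\|^2\le\lambda$ for a.e. $(x,y)\in F$, and by symmetry $\|w_x\|^2\le\lambda$. Since $\langle w_x,w_y\rangle=\lambda$ there, we get $w_x=w_y$. For a.e. triple as above, it follows that $W(y,z)=W(x,z)>0$, a contradiction.

*Part (c).* Let $(\varepsilon_j,\tau_j)\to(\varepsilon,\tau)\in\mathcal U$, with maximizers $W_j$. By (6), a maximizer at $(\varepsilon,\tau)$ is bounded away from $0$ and $1$. Perturbing it in the directions $1$ and $G$ reaches all nearby constraints, so
$$\liminf_j S(W_j)\ge s(\varepsilon,\tau).$$
Any subsequential cut-norm limit $W$ of the relabeled $W_j$ is therefore a maximizer, and $S(W_j)\to S(W)$. This proves continuity of $s$.

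Since $h''\le-4$,
$$2\|W_j-W\|^2\le S(W)-S(W_j)+\langle h'(W),W_j-W\rangle\longrightarrow0 .$$
So the corresponding kernels $G_j$ converge to $G$ in $L^2$, and the measure of $\{W_j\in\{0,1\}\}$ tends to zero. As $G$ is non-constant, Lemma 2 applies to $W_j$ for large $j$ along the subsequence. Hence $(\varepsilon,\tau)$ is not a limit of points of $\mathcal E$. ∎

### B. Derivation of the optimality conditions (8) and (9)

By (6), $W$ is bounded away from $0$ and $1$. Let $L=S+\alpha E+\frac\beta3T$, and put
$$k=\log(1+e^{\alpha+\beta G})=h(W)+W(\alpha+\beta G).$$

Replace $W$ by $W+\delta D$, with $D$ bounded and symmetric, and replace the vertex measure by $(1+\delta g)\,dx$. For small $|\delta|$, a monotone change of variables turns this into an ordinary graphon.

Expand $L$ in $\delta$. By (6), the terms containing $h'(W)+\alpha+\beta G$ vanish. The change in $L$ is
$$\delta\int g(x)\Psi(w_x)\,dx+\delta^2Q+O(\delta^3),$$
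where
$$Q=\iint k\,g(x)g(y)+\beta\langle D,M\rangle-\iint\frac{D^2}{2W(1-W)}+\beta\iiint D(x,y)D(x,z)W(y,z).\tag{17}$$

The constraints are preserved to first order when
$$\langle D,1\rangle=-2d_g,\qquad\langle D,G\rangle=-t_g.\tag{18}$$
These equations have a solution $D_0\in\operatorname{span}\{1,G\}$ with $\|D_0\|^2\le C'(d_g^2+t_g^2)$.

For any $D$ satisfying (18), a further $O(\delta^2)$ correction in $\operatorname{span}\{1,G\}$ preserves the constraints exactly. By (6), this correction changes $L$ by only $O(\delta^3)$. Optimality for both signs of $\delta$ then gives
$$\int g(x)\Psi(w_x)\,dx=0,\qquad Q\le0.$$
The first identity says that $\Psi(w_x)$ is a.e. constant. Together with (6) and continuity, this proves (8).

The last two terms in (17) sum to at least $-A_0\|D\|^2$, where
$$A_0=|\beta|+\operatorname{ess\,sup}\frac1{2W(1-W)} .$$
Choose $D=D_0+\frac{\beta}{2A_0}(M-PM)$, which is bounded and satisfies (18). Its two summands are orthogonal. With $c=\beta^2/(4A_0)$, we get
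$$0\ge Q\ge\iint k\,g(x)g(y)+c\big(\|M\|^2-\|PM\|^2\big)-|\beta|\,\|D_0\|\,\|PM\|-A_0\|D_0\|^2 .$$
Finally,
$$|\beta|\,\|D_0\|\,\|PM\|\le\kappa\|PM\|^2+\frac{\beta^2}{4\kappa}\|D_0\|^2,$$
which proves (9). ∎

### C. Proof of Lemma 1

*Part (a).* Let $w\in Z$. Since $1+e^{\ell_w}=1/(1-w)$,
$$-|w|\le\log|1+e^{\ell_w}|\le\log2+|\ell_w| .$$
The equality $\Psi(w)=\psi_0$ therefore gives $|\operatorname{Re}t(w)|=O(1+\|w\|)$.

For a complex number $\ell$ with real part $a\neq0$,
$$|a\,\sigma(\ell)|\le\frac{|a|}{|1-e^{-a}|}\le1+|a| .$$
So $|w\operatorname{Re}\ell_w|\le1+|\ell_w|$ pointwise. Since $W$ is real and symmetric,
$$\beta\operatorname{Im}t(w)=2\beta\langle\operatorname{Im}w,W\operatorname{Re}w\rangle=2\int(\operatorname{Im}w)(\operatorname{Re}\ell_w-\alpha)=O(1+\|w\|).$$

*Part (b).* The map $w\mapsto\ell_w$ is bounded and affine from $L^2$ to $L^\infty$. So $\Xi(w)=w-\sigma(\ell_w)$ is holomorphic on $\Omega$. Its derivative $\Xi'(z)=1-\beta\sigma'(\ell_z)W$ is the identity minus a compact operator. It has a finite-dimensional kernel and a closed range of finite codimension.

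Let $\Pi$ be a projection onto that range. By the implicit function theorem, $\{\Pi\Xi=0\}$ is a finite-dimensional complex manifold near $z$. Its dimension $n$ is positive, because $z$ is non-isolated. Let $\chi$ be a coordinate parametrization with $\chi(0)=z$. The finitely many equations $(1-\Pi)\Xi\circ\chi=0$ define an analytic set $Y$, which parametrizes the zeros of $\Xi$ near $z$.

It remains to check the condition $\Psi=\psi_0$. Near $z$, the function $\Psi$ equals, up to a constant, the real part of the holomorphic function
$$2\int\log\frac{1+e^{\ell_w}}{1+e^{\ell_z}}-\beta t(w),$$
with the principal logarithm. Its derivative in a direction $v$ is $-2\beta\langle\Xi(w),Wv\rangle$, which vanishes on $\chi(Y)$. Hence $\Psi\circ\chi$ is constant on each local irreducible component of $Y$ through $0$.

So $Y=\chi^{-1}(Z)$ near $0$. Shrinking and rescaling the coordinate domain completes the proof. ∎

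### D. Derivation of the KKT condition (14)

Replacing $W$ by $\max(W,p)$ preserves feasibility, and it lowers $I_p$ unless $W\ge p$. So $W\ge p$, and the gradient $\nabla t_H(W)$ is bounded above and below by positive constants. Also $W\not\equiv1$, since a slightly smaller constant is feasible and better.

Choose $\gamma>0$ such that $D_0=1_{\{W<1-\gamma\}}$ is nonzero. Define $\beta$ by requiring $L=S+\alpha E+\beta t_H$ to have zero derivative in the direction $D_0$. Explicitly,
$$\beta=\frac{\langle\operatorname{logit}W-\alpha,D_0\rangle}{\langle\nabla t_H(W),D_0\rangle}\ge0 .$$

Given $w$, scale the old vertices to total mass $1-\delta$. Add a class of mass $\delta$ with row $w$ and no internal edges. The derivative of $L$ at $\delta=0$ is
$$\Phi(w)-2\big(S(W)+\alpha E(W)\big)-\beta|V(H)|\,t_H(W)=\Phi(w)-\int\Phi(w_x)\,dx .$$

An $O(\delta)$ multiple of $D_0$ restores the value of $t_H$ and changes $L$ by $O(\delta^2)$. With $t_H$ fixed, $L$ and $-I_p$ differ by a constant. So optimality makes the derivative above nonpositive, which is (14). ∎
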